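\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\FF{{\mathbb F}}
\def\GG{{\mathcal G}}
\def\mm{{\mathfrak m}}
\def\Diff{{\sf Diff}}
\def\ord{\operatorname{ord}}

\begin{document}

\title{On bounded cohomology of the diffeomorphism group of a disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact smooth manifold with non-empty boundary. We prove that the discrete group of smooth diffeomorphisms of $M$ fixing the boundary pointwise has infinite-dimensional bounded cohomology in degrees $2$ and $3$, and in all degrees $\geq 2$ if $\dim M\geq 2$. In particular, the theorem of Fournier-Facio, Monod and Nariman on homeomorphisms of a disc fails in the smooth category. We also prove that every bounded class of a finitely generated free group extends to its pro-$p$-completion.
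\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a discrete group. Its bounded cohomology $H^m_b(G)$ is the cohomology of the complex of bounded real cochains, and there is a comparison map
$$H^m_b(G)\longrightarrow H^m(G,\RR).$$
The group is called \emph{boundedly acyclic} if $H^m_b(G)=0$ for all $m\geq 1$. For a compact smooth manifold $M$ we denote by $\Diff^\infty(M,\partial)$ the group of smooth diffeomorphisms that fix $\partial M$ pointwise. All groups in this paper are viewed as discrete groups.

Many transformation groups are boundedly acyclic. Matsumoto and Morita \cite{MM} proved this for compactly supported homeomorphisms of $\RR^n$, and Monod and Nariman \cite{MN} for compactly supported diffeomorphisms. Fournier-Facio, Monod and Nariman \cite{FMN} proved it for the groups of all orientation-preserving homeomorphisms and diffeomorphisms of $\RR^n$. They also proved it for the group of homeomorphisms of the disc $D^n$ fixing the boundary. As far as we know, the smooth counterpart of the last result has remained open in every dimension $n\geq 1$.

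\medskip
\noindent{\bf Problem.} Is the group $\Diff^\infty(D^n,\partial)$ boundedly acyclic?
\medskip

We show that the answer is negative for all $n$.

\medskip
\noindent{\bf Main Theorem.} Let $M$ be a compact smooth manifold with non-empty boundary. Then $H^m_b(\Diff^\infty(M,\partial))$ is infinite-dimensional for $m=2,3$. If $\dim M\geq 2$, it is infinite-dimensional for every $m\geq 2$.
\medskip

The same holds for the identity component of this group. In degrees $2$ and $3$ it also holds for real analytic diffeomorphisms of $D^n$ fixing the boundary. Our classes depend only on Taylor series at boundary points, but they cannot be seen on jets of finite order, because these form solvable groups. For this reason the method says nothing about $C^r$-diffeomorphisms with $r<\infty$.

Here is the plan of the proof. We look for a non-abelian free subgroup $F\subseteq G$ such that the restriction
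\begin{equation}\label{eq_restriction}
H^m_b(G)\longrightarrow H^m_b(F)
\end{equation}
is onto. This is enough in degrees $2$ and $3$, because $H^2_b(F)$ and $H^3_b(F)$ are infinite-dimensional by theorems of Brooks \cite{Brooks} and Soma \cite{Soma}.

In Section 2 we attach a division ring $E$ of Malcev--Neumann series to a group $G$ with a suitable normal series. We call $a_1,\dots,a_r\in G$ \emph{independent} if the elements $1\otimes(a_i-1)$ are linearly independent in $E\otimes_{k[G]}I(G)$, where $I(G)$ is the augmentation ideal. This is a version of $L^2$-independence in the sense of Antol\'in and Jaikin-Zapirain \cite{AJ}. The description of $E$ is close to the Novikov ring methods of Kielak \cite{Kielak} and Fisher and Klinge \cite{FK}. Proposition \ref{prop_criterion} shows that independence can be tested in crossed products over solvable quotients of $G$.

In Section 3 we prove that independent elements generate a free subgroup for which \eqref{eq_restriction} is onto (Theorem \ref{theorem_extension}). Two earlier ideas are used. Ionin, Ivanov, Kuzminskiy and Mikhailov \cite[Lemma 2.3]{IIKM} truncate a derivation with values in a division ring to make a normal subgroup act on a tree. Bucher, Burger, Frigerio, Iozzi, Pagliantini and Pozzetti \cite{BBFIPP} extend bounded cocycles from the vertices of a tree. We combine these constructions with averaging over a solvable quotient.

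Section 4 deals with operators on $\RR[\![x_1,\dots,x_n]\!]$. Formal diffeomorphisms that are close to the identity lie in a Noetherian ring of differential operators of infinite order. We show that the remaining formal diffeomorphisms generate a crossed product over this ring (Proposition \ref{prop_crossed}). In Section 5 we deduce that formal diffeomorphisms with algebraically independent coefficients are independent. Section 6 passes from Taylor series to manifolds.

The method also applies to completions of a free group $F$ of finite rank $\geq 2$. Bousfield \cite{Bousfield} showed that the pronilpotent completion of $F$ has uncountable second homology. The homology of this completion, and the higher homology of the pro-$p$-completion $\hat F_p$, are described in \cite{IIKM}. These results do not address bounded classes. We prove that the map
$$H^m_b(\hat F_p)\longrightarrow H^m_b(F)$$
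is onto for all $m$ (Theorem \ref{theorem_prop}). It follows that the Gromov seminorm on $H_2(\hat F_p,\RR)$ is non-zero, although $\hat F_p$ has finite commutator width (Corollary \ref{cor_norm}).

\section{Malcev--Neumann series and independent elements}

An \emph{ordered series} in a group $G$ is a chain of normal subgroups
$$G=G_0\supseteq G_1\supseteq G_2\supseteq\dots,\qquad \bigcap_j G_j=1,$$
in which every factor $G_j/G_{j+1}$ is a totally ordered abelian group, and the order is preserved by conjugation by $G$. Such a group $G$ is torsion-free. Each quotient $G/G_j$ is solvable and carries a lexicographic bi-invariant order. The projections between these quotients are weakly monotone.

Let $Q=G/G_j$. A crossed product $S=R*Q$ is a $Q$-graded ring $\bigoplus_q S_q$ with $S_1=R$ such that every $S_q$ contains a unit. We denote by $R(\!(Q)\!)$ the ring of formal sums $\sum_q s_q$, $s_q\in S_q$, with well-ordered support. We use two standard facts.
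\begin{itemize}
\item[(a)] If $y\in R(\!(Q)\!)$ is supported on $\{q>1\}$, then $\sum_{m\geq 0} y^m$ is defined in $R(\!(Q)\!)$ and is inverse to $1-y$. Hence $R(\!(Q)\!)$ is a division ring if $R$ is one (Malcev and Neumann, see \cite[\S 13.2]{Passman}).
\item[(b)] If $R$ is a left Ore domain, then so is $R*Q$. Indeed, left Ore domains are closed under skew Laurent extensions and directed unions, and $Q$ has a finite normal series with torsion-free abelian factors.
\end{itemize}

Fix a field $k$. The group algebra $k[G]$ is a crossed product $k[G_j]*(G/G_j)$, and we set
$$E_j=k[G_j](\!(G/G_j)\!).$$
Thus $E_j$ consists of the formal sums $\sum\lambda_gg$ whose support meets every coset of $G_j$ in a finite set and has well-ordered image in $G/G_j$. Then $E_j$ is a subring of $E_{j+1}$. Put $E=\bigcup_jE_j$.

\begin{Lemma}\label{lemma_division}
The ring $E$ is a division ring.
\end{Lemma}
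\begin{proof}
Let $0\ne x\in E_j$. The least coset of $G_j$ meeting the support of $x$ contains finitely many elements of the support. Choose $l\geq j$ so that they are distinct modulo $G_l$. Then $x=\lambda g(1-y)$, where $\lambda\in k^\times$, $g\in G$, and $y\in E_l$ is supported on cosets $>1$ in $G/G_l$. By (a), $x$ is invertible in $E_l$.
\end{proof}

A \emph{derivation} from $G$ to a left $G$-module is a map $u$ such that $u(gh)=u(g)+gu(h)$. Derivations to a $k[G]$-module correspond to homomorphisms from the augmentation ideal $I(G)\subseteq k[G]$. We say that $a_1,\dots,a_r\in G$ are \emph{independent} (over $k$) if the vectors $1\otimes(a_i-1)$ are linearly independent in the left $E$-vector space $E\otimes_{k[G]}I(G)$.

\begin{Lemma}\label{lemma_fox}
Let $a_1,\dots,a_r$ be independent and $F=\langle a_1,\dots,a_r\rangle$. Then $F$ is free on $a_1,\dots,a_r$. There are derivations $\theta_1,\dots,\theta_r:G\to E$ such that $\theta_i(F)\subseteq k[F]$ and
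\begin{equation}\label{eq_fox}
f-1=\sum_i\theta_i(f)(a_i-1),\qquad f\in F.
\end{equation}
\end{Lemma}
\begin{proof}
Choose $E$-linear functionals dual to the vectors $1\otimes(a_i-1)$. They give derivations $\theta_i$ with $\theta_i(a_i)=1$ and $\theta_i(a_l)=0$ for $l\neq i$. Hence $\theta_i(F)\subseteq k[F]$. Both sides of \eqref{eq_fox} are derivations on $F$, and they agree on the generators.

Let $P$ be the kernel of the map to $F$ from the free group on $r$ letters. The kernel of the map $k[F]^r\to I(F)$ given by the elements $a_i-1$ is $k\otimes P_{ab}$. It vanishes by independence. Since $P$ is free, $P=1$.
\end{proof}

\begin{Proposition}\label{prop_criterion}
Suppose that distinct elements $a_1,\dots,a_r\in G$ are not independent. Then the following holds for all sufficiently large $j$.

Let $S=R*(G/G_j)$ be a crossed product of $k$-algebras, where $R$ is a Noetherian domain. Let $\rho:G\to GL_d(S)$ be a homomorphism such that the entries of $\rho(g)$ lie in $S_{gG_j}$. Then there are rows $s_1,\dots,s_r\in S^d$, not all zero, such that
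$$s_1u(a_1)+\dots+s_ru(a_r)=0$$
for every left $S$-module $W$ and every derivation $u:G\to W^d$. Here $G$ acts on the columns $W^d$ through $\rho$.
\end{Proposition}
\begin{proof}
After renumbering we have $\sum_i\xi_i\otimes(a_i-1)=0$ with $\xi_i\in E$ and $\xi_1=1$. The module $I(G)$ has generators $e_g$, $g\in G$, and relations $e_{gh}-e_g-ge_h$. So $\sum\xi_ie_{a_i}$ is an $E$-linear combination of finitely many of these relations.

Write these relations as the rows of a matrix over $k[G]$. Its columns $J_x$ are indexed by a finite set $X\subseteq G$ containing all the $a_i$. Then
\begin{equation}\label{eq_relations}
\sum_{x\in X}J_x\,u(x)=0
\end{equation}
for every derivation $u$. Moreover, there is a row $\zeta$ over $E$ such that $\zeta J_{a_1}=1$ and $\zeta J_x=0$ for $x\notin\{a_1,\dots,a_r\}$. Take any $j$ such that the entries of $\zeta$ lie in $E_j$, and put $Q=G/G_j$.

Let $\Delta$ be the division ring of fractions of $R$. Then $S\subseteq\Delta*Q\subseteq\Delta(\!(Q)\!)$. By (a) and (b), the division ring of left fractions $\mathcal O$ of $S$ exists and embeds in $\Delta(\!(Q)\!)$. The map $\rho:k[G]\to M_d(S)$ preserves the $Q$-grading, so it extends termwise to a ring homomorphism
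$$\rho:E_j\longrightarrow M_d\bigl(\Delta(\!(Q)\!)\bigr).$$
The first row $\eta$ of the block matrix $\rho(\zeta)$ satisfies
$$\eta\,\rho(J_{a_1})=(1,0,\dots,0),\qquad \eta\,\rho(J_x)=0\quad\text{for }x\notin\{a_1,\dots,a_r\}.$$
This is a linear system with coefficients in $\mathcal O$. Applying a right $\mathcal O$-linear retraction $\Delta(\!(Q)\!)\to\mathcal O$ to $\eta$, we get a solution over $\mathcal O$. Clearing its denominators on the left, we get a row $\eta'$ over $S$ with $\eta'\rho(J_{a_1})\ne0$ and $\eta'\rho(J_x)=0$ for $x\notin\{a_1,\dots,a_r\}$. By \eqref{eq_relations}, the rows $s_i=\eta'\rho(J_{a_i})$ are as required.
\end{proof}

\section{Extension of bounded cocycles}

For a set $X$, denote by $Z^m(X)$ the space of bounded alternating functions $c:X^{m+1}\to\RR$ such that
$$\sum_{i=0}^{m+1}(-1)^ic(x_0,\dots,\widehat{x_i},\dots,x_{m+1})=0.$$
We write $\|c\|$ for the supremum norm. Every class in $H^m_b(G)$ is represented by a $G$-invariant element of $Z^m(G)$, and $H^1_b(G)=0$ (see \cite{Frigerio}).

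We say that a subgroup $F\subseteq G$ has the \emph{extension property} if, for all $m\geq2$, every $F$-invariant $c\in Z^m(F)$ is the restriction of a $G$-invariant $C\in Z^m(G)$ with $\|C\|=\|c\|$. In this case \eqref{eq_restriction} is onto for all $m$. The property can be pulled back: if $H\to G$ maps a subgroup $F'$ isomorphically onto $F$, then $F'$ has the extension property in $H$.

Two functions on a set are \emph{almost equal} if they differ at finitely many points. Groups act on trees without inversions.

\begin{Theorem}[{Almost Stability Theorem \cite[Th.\ III.8.5]{DD}}]\label{theorem_AST}
Let a group $N$ act on a set $Y$ with finite stabilizers. Let $V$ be an $N$-stable almost equality class of functions from $Y$ to a non-empty set. Then $V$ is the vertex set of an $N$-tree with finite edge stabilizers.
\end{Theorem}

\begin{Corollary}\label{cor_tree}
Let $N$ be a torsion-free subgroup of $G$ and $\beta:N\to k[G]$ a derivation. Then $k[G]$, with the action $h*v=hv+\beta(h)$, is the vertex set of an $N$-tree with trivial edge stabilizers.
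\end{Corollary}
\begin{proof}
The group $N$ acts freely on $G$, so the module $k^G$ of all functions is coinduced. Hence $\beta(h)=hw-w$ for some $w\in k^G$. The map $v\mapsto w+v$ identifies our $N$-set with the almost equality class of $w$.
\end{proof}

The next lemma is the construction of \cite{BBFIPP}, in the form we need.

\begin{Lemma}\label{lemma_median}
Let $T$ be an $N$-tree with trivial edge stabilizers. Let $\phi$ be an equivariant map from an $N$-set $X$ to the vertices of $T$, and put $X_v=\phi^{-1}(v)$. Let $m\geq 2$, and let $c_v\in Z^m(X_v)$ be an $N$-invariant family with $\|c_v\|\leq1$. Then there is an $N$-invariant $C\in Z^m(X)$ with $\|C\|\leq1$ that restricts to $c_v$ on each $X_v$.
\end{Lemma}
\begin{proof}
We consider only the vertices $v$ with $X_v\neq\emptyset$. The group $N$ acts freely on the pairs $(v,e)$, where $e$ is an edge at $v$. So we can choose points $x(v,e)\in X_v$ equivariantly. Define $p_v:X\to X_v$ as follows. On $X_v$ it is the identity. For $x\notin X_v$ put $p_v(x)=x(v,e)$, where $e$ is the first edge on the path from $v$ to $\phi(x)$. Set
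$$C(x_0,\dots,x_m)=\sum_vc_v(p_vx_0,\dots,p_vx_m).$$

If the term of $v$ is non-zero, then $p_vx_0,p_vx_1,p_vx_2$ are distinct. Hence no two of $\phi(x_0),\phi(x_1),\phi(x_2)$ lie in the same component of $T\setminus\{v\}$, and $v$ is their median. Thus at most one term is non-zero, and $\|C\|\leq 1$. Each term is an alternating cocycle, and $N$ permutes the terms, so $C$ is an invariant element of $Z^m(X)$. Finally, $p_{v'}$ is constant on $X_v$ for $v'\neq v$, so $C$ restricts to $c_v$.
\end{proof}

\begin{Theorem}\label{theorem_extension}
Let $G$ be a group with an ordered series, and let $a_1,\dots,a_r\in G$ be independent over some field $k$. Then the free subgroup $F=\langle a_1,\dots,a_r\rangle$ has the extension property.
\end{Theorem}
\begin{proof}
Let $c\in Z^m(F)$ be $F$-invariant with $\|c\|=1$. We use the topology of pointwise convergence, in which the functions bounded by $1$ on a given set form a compact space.

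It is enough to extend $c$, with norm $1$, to every finitely generated subgroup $\Gamma$ with $F\subseteq\Gamma\subseteq G$. Indeed, consider the functions $G^{m+1}\to[-1,1]$ whose restriction to $\Gamma^{m+1}$ is such an extension. They form a closed set, which decreases as $\Gamma$ grows. Any point in the intersection of these sets is an extension to $G$.

Fix $\Gamma$. Let $\Omega\subseteq\Gamma^{m+1}$ be the set of tuples contained in one left coset of $F$. The formula
$$c(gf_0,\dots,gf_m)=c(f_0,\dots,f_m)$$
extends $c$ to a $\Gamma$-invariant function on $\Omega$. Put
$$\mathcal K=\{C\in Z^m(\Gamma)\ \mid\ \|C\|\leq1,\ C|_\Omega=c\}.$$
This set is compact, convex and $\Gamma$-invariant. We need a fixed point of $\Gamma$ in it.

Take the derivations $\theta_i$ of Lemma \ref{lemma_fox}. Since $\Gamma$ is finitely generated, there is $j$ such that $\theta_i(\Gamma)\subseteq E_j$ for all $i$. Put $N=\Gamma\cap G_j$. The group $\Gamma/N$ is solvable, hence amenable, and it acts on the compact convex set $\mathcal K^N$ of $N$-fixed points. So it suffices to show that $\mathcal K^N\neq\emptyset$. By compactness, it suffices to find, for each finite $\Omega_0\subseteq\Omega$, an $N$-invariant $C\in Z^m(\Gamma)$ with $\|C\|\leq 1$ and $C=c$ on $\Omega_0$.

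For a finite set $Y\subseteq G/G_j$, let $\pi:E_j\to k[G]$ delete all the terms outside the cosets in $Y$. This map is left $k[N]$-linear. Define
$$\phi:\Gamma\to k[G],\qquad \phi(g)=g-\sum_i\pi(\theta_i(g))\,(a_i-1).$$
It has three properties.

(1) For $h\in N$ we have $\phi(hg)=h\phi(g)+\beta(h)$, where
$$\beta(h)=-\sum_i\pi(\theta_i(h))(a_i-1).$$
The map $\beta:N\to k[G]$ is a derivation. Both claims follow from the $k[N]$-linearity of $\pi$.

(2) Every fibre of $\phi$ lies in one left coset of $F$, because the image of $\phi(g)$ in $k[G/F]$ is $gF$.

(3) Let $g\in\Gamma$ and $f\in F$. If $Y$ contains all the cosets that meet the supports of the elements $g\theta_i(f)\in k[G]$, then $\phi(gf)=\phi(g)$. Indeed, in this case \eqref{eq_fox} gives
$$\phi(gf)-\phi(g)=gf-g-g\sum_i\theta_i(f)(a_i-1)=0.$$

By (3) we can choose $Y$ so that every tuple of $\Omega_0$ lies in one fibre of $\phi$. By (1) and Corollary \ref{cor_tree}, $\phi$ is an $N$-equivariant map to the vertices of a tree with trivial edge stabilizers. By (2), $c$ restricts to an $N$-invariant family of cocycles on the fibres of $\phi$. Lemma \ref{lemma_median} gives the required $C$.
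\end{proof}

\section{Technical results about differential operators}

Let $A=\RR[\![x_1,\dots,x_n]\!]$, let $\mm$ be its maximal ideal and $K$ its field of fractions. The $\mm$-adic order extends to a valuation $\ord$ on $K$. Let $B\subseteq GL_n(\RR)$ be the group of upper triangular matrices with positive diagonal.

Denote by $\GG$ the group of $\RR$-algebra automorphisms of $A$ that act on $\mm/\mm^2$ by an element of $B$. For $j\geq1$, let $\GG(j)$ be the normal subgroup of automorphisms acting trivially on $A/\mm^{j+1}$.

\begin{Lemma}\label{lemma_series}
The group $\GG$ has an ordered series whose terms, apart from finitely many, are the groups $\GG(j)$.
\end{Lemma}
\begin{proof}
Filter $\GG/\GG(1)=B$ by the usual series, whose factors are the diagonal and the successive superdiagonals. Continue with the factors
$$\GG(j)/\GG(j+1)\cong{\sf Hom}(\mm/\mm^2,\mm^{j+1}/\mm^{j+2}).$$
Each factor is a finite-dimensional real vector space. The group $\GG$ acts on it through $B$, preserving a full flag and acting by positive scalars on the quotients of the flag. A lexicographic order adapted to the flag is invariant.
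\end{proof}

Fix $j\geq1$ and put $s=j+\frac12$. On the ring $A[\partial_1,\dots,\partial_n]$ of differential operators define
$$w\Bigl(\sum_\alpha c_\alpha\frac{\partial^\alpha}{\alpha!}\Bigr)=\min_\alpha\,(\ord c_\alpha-s|\alpha|).$$
Since $s>1$, the Leibniz rule shows that $w$ defines a ring filtration, indexed by $\frac12\ZZ$. Its graded ring is a commutative polynomial ring over $\RR$ in $2n$ variables. Let $R$ be the completion. It consists of the series
$$P=\sum_\alpha c_\alpha\frac{\partial^\alpha}{\alpha!},\qquad c_\alpha\in A,\qquad \ord c_\alpha-s|\alpha|\to\infty .$$
Rings of this kind are familiar in non-archimedean analysis, see for instance \cite{AW}.

A complete filtered ring whose graded ring is a Noetherian domain is itself a Noetherian domain. So $R$ is a Noetherian domain. For a differential operator $P$ and $f\in A$ we have $\ord(Pf)\geq w(P)+\ord f$. Hence $R$ acts on $A$.

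\begin{Lemma}\label{lemma_independence}
Let $g_1,\dots,g_l\in\GG$ be distinct modulo $\GG(j)$, and let $P_1,\dots,P_l\in R$. If $\sum_ig_iP_i=0$ as an operator on $A$, then all $P_i$ are zero.
\end{Lemma}
\begin{proof}
Let $z=(z_1,\dots,z_n)$ be new variables. Define $K$-linear maps $L_i:K[z]\to K$ by $L_i(z^\gamma)=g_iP_i(x^\gamma)$. Then $\sum_iL_i=0$.

Write $P_i=\sum c_{i\alpha}\partial^\alpha/\alpha!$ and $p_i=(g_ix_1,\dots,g_ix_n)\in A^n$. We have
$$L_i(z^\gamma)=\sum_\alpha\binom{\gamma}{\alpha}p_i^{\gamma-\alpha}g_i(c_{i\alpha}),$$
which by the binomial formula means that
\begin{equation}\label{eq_L}
L_i\bigl((z-p_i)^\alpha\bigr)=g_i(c_{i\alpha}).
\end{equation}
In particular $L_i=0$ implies $P_i=0$. Define the Gauss valuation $v_i$ on $K[z]$ by
$$v_i\Bigl(\sum_\alpha f_\alpha(z-p_i)^\alpha\Bigr)=\min_\alpha\,(\ord f_\alpha+s|\alpha|).$$
Then \eqref{eq_L} gives
\begin{equation}\label{eq_continuity}
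\ord L_i(f)\geq v_i(f)+w(P_i),\qquad f\in K[z].
\end{equation}

We prove that all $L_i$ vanish by induction on $l$. The case $l=1$ is clear, so let $l\geq2$. Let $\mu$ be the minimum of $\ord(p_{i\nu}-p_{i'\nu})$ over all $i,i',\nu$. Since the $g_i$ are distinct modulo $\GG(j)$, we have $\mu\leq j<s$. Renumber so that the minimum is attained at $(1,2,\nu)$, and put
$$t=\frac{z_\nu-p_{1\nu}}{p_{2\nu}-p_{1\nu}},\qquad t_i=t(p_i)\in K.$$
Then $t_1=0$, $t_2=1$, $\ord t_i\geq0$ and $v_i(t-t_i)=s-\mu>0$. The set $I=\{i\mid\ord t_i>0\}$ contains $1$ and does not contain $2$. The polynomial
$$e_0=\prod_{i\notin I}(1-t/t_i)$$
satisfies $v_i(e_0-1)>0$ for $i\in I$, and $v_i(e_0)>0$ for $i\notin I$.

Put $e_{m+1}=3e_m^2-2e_m^3$. Then $1-e_{m+1}=(1-e_m)^2(1+2e_m)$. Hence $v_i(e_m-1)\to\infty$ for $i\in I$, and $v_i(e_m)\to\infty$ for $i\notin I$. Using \eqref{eq_continuity}, we pass to the limit in $\sum_iL_i(e_mf)=0$ and get $\sum_{i\in I}L_i(f)=0$ for all $f$. Thus both $\sum_{i\in I}L_i$ and $\sum_{i\notin I}L_i$ vanish, and the induction hypothesis applies to each of them.
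\end{proof}

In particular $R$ acts faithfully on $A$, and we regard it as a ring of operators.

\begin{Proposition}\label{prop_crossed}
The ring $S$ of operators on $A$ generated by $R$ and $\GG$ is a crossed product $R*(\GG/\GG(j))$. Its component of degree $g\GG(j)$ is $Rg$.
\end{Proposition}
\begin{proof}
Conjugation by $g\in\GG$ preserves $\ord$ on $A$ and sends each $\partial_\nu$ to an element of $\sum_\mu A\partial_\mu$. So it does not decrease $w$, and $gRg^{-1}=R$.

Let $g\in\GG(j)$ and $h_\nu=g(x_\nu)-x_\nu\in\mm^{j+1}$. Taylor's formula gives $g=\sum_\alpha h^\alpha\partial^\alpha/\alpha!$, and $\ord h^\alpha-s|\alpha|\geq|\alpha|/2$. Hence $\GG(j)\subseteq R$.

It follows that $S$ is the sum of the sets $Rg=gR$, where $g$ runs over coset representatives of $\GG(j)$. The sum is direct by Lemma \ref{lemma_independence}.
\end{proof}

\section{Formal diffeomorphisms and free pro-$p$-groups}

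\begin{Theorem}\label{theorem_formal}
Let $0\neq b\in\mm^2$ be a polynomial with rational coefficients. Let $h_{i\nu}\in A$, for $1\leq i\leq r$ and $1\leq\nu\leq n$, be power series whose coefficients, taken all together, are algebraically independent over $\QQ$. Define $a_i\in\GG$ by
$$a_i(x_\nu)=x_\nu+b\,h_{i\nu}.$$
Then $a_1,\dots,a_r$ freely generate a free subgroup of $\GG$ with the extension property.
\end{Theorem}
\begin{proof}
By Lemma \ref{lemma_fox} and Theorem \ref{theorem_extension}, it is enough to prove that the $a_i$ are independent over $\RR$, for the series of Lemma \ref{lemma_series}. Assume that they are not. Take $j$ so large that Proposition \ref{prop_criterion} applies to the term $\GG(j)$, and let $S$ be the ring of Proposition \ref{prop_crossed}. It is a domain by (b).

Identify a formal vector field $v=\sum v_\nu\partial_\nu$ with the column $(v_\nu)\in A^n$. The group $\GG$ acts on vector fields by conjugation:
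$$(gvg^{-1})_\nu=\sum_\mu g\bigl(\partial_\mu(g^{-1}x_\nu)\bigr)\,g(v_\mu).$$
This action is given by a homomorphism $\rho:\GG\to GL_n(S)$, and the entries of $\rho(g)$ lie in $Ag\subseteq Rg$. By Proposition \ref{prop_criterion} there are rows $s_i\in S^n$, not all zero, such that
\begin{equation}\label{eq_dependence}
\sum_is_i\,u(a_i)=0
\end{equation}
for every derivation $u:\GG\to A^n$.

Let $\delta$ be a derivation of the field $\RR$. Applied coefficientwise, it gives a derivation of the ring $A$. For $g\in\GG$ the operator
$$u_\delta(g)=g\delta g^{-1}-\delta$$
is an $\RR$-linear derivation of $A$, that is, a formal vector field. Clearly $u_\delta(gh)=u_\delta(g)+gu_\delta(h)g^{-1}$, so \eqref{eq_dependence} holds for $u_\delta$. Since $\delta(x_\nu)=0$ and $\delta(b)=0$, we have
$$u_\delta(a_i)(a_ix_\nu)=-\delta(a_ix_\nu)=-b\,\delta(h_{i\nu}).$$

Now take arbitrary vector fields $v^1,\dots,v^r\in bA^n$. Then $v^i(a_ix_\nu)\in bA$. A derivation of $\RR$ can take arbitrary values on an algebraically independent set. So there is $\delta$ such that $-b\,\delta(h_{i\nu})=v^i(a_ix_\nu)$ for all $i,\nu$. The series $a_ix_1,\dots,a_ix_n$ form a system of coordinates, hence $u_\delta(a_i)=v^i$.

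Therefore $\sum_is_iv^i=0$ for all $v^i\in bA^n$. This means that every entry $\sigma$ of every $s_i$ satisfies $\sigma b=0$ in $S$. Since $S$ is a domain, all $s_i$ vanish, which is a contradiction.
\end{proof}

For free pro-$p$-groups the criterion is easier to apply.

\begin{Theorem}\label{theorem_prop}
A finitely generated free group $F$ has the extension property in its pro-$p$-completion $\hat F_p$. It also has this property in its pronilpotent and profinite completions.
\end{Theorem}
\begin{proof}
The factors of the closed lower central series of $\hat F_p$ are central and are free $\ZZ_p$-modules. Any orders on these factors make it an ordered series. We claim that a basis $a_1,\dots,a_r$ of $F$ is independent over $\FF_p$.

Assume that it is not. Let $Q$ be the quotient by a sufficiently deep term of the series. Apply Proposition \ref{prop_criterion} with $R=\FF_p$, $S=\FF_p[Q]$, $d=1$ and the obvious $\rho$. We get elements $s_1,\dots,s_r\in\FF_p[Q]$, not all zero.

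Take for $W$ the completed group algebra $\FF_p[\![Q]\!]$. The group $W\rtimes Q$ is a pro-$p$-group. So for each $i$ there is a derivation $u:\hat F_p\to W$ with $u(a_i)=1$ and $u(a_l)=0$ for $l\neq i$. Hence $s_i$ maps to zero in $W$. Since $Q$ is profinite, $\FF_p[Q]$ embeds in $W$, and all $s_i$ vanish. This contradiction proves the claim, and Theorem \ref{theorem_extension} applies.

The other two completions map to $\hat F_p$ compatibly with the inclusions of $F$.
\end{proof}

\begin{Corollary}\label{cor_norm}
Let $F$ have finite rank $r\geq2$. Then $H^2_b(\hat F_p)$ is infinite-dimensional and embeds in $H^2(\hat F_p,\RR)$. The classes of zero Gromov seminorm have infinite codimension in $H_2(\hat F_p,\RR)$.
\end{Corollary}
\begin{proof}
The dimension is infinite by Theorem \ref{theorem_prop} and \cite{Brooks}. Every element of the derived subgroup of $\hat F_p$ is a product of $r$ commutators \cite[proof of Prop.\ 1.19]{DDMS}. Hence every homogeneous quasimorphism vanishes on the derived subgroup and is a homomorphism. This means that the comparison map is injective in degree two (see \cite{Frigerio}). So $H^2_b(\hat F_p)$ embeds in the dual of $H_2(\hat F_p,\RR)$, and its elements vanish on the classes of zero seminorm.
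\end{proof}

\section{Proof of Main Theorem}

For the higher degrees we use a known property of cross products (compare \cite{Loeh}).

\begin{Lemma}\label{lemma_cross}
Let $H$ and $F$ be groups and $0\neq\beta\in H^2_b(F)$. Then the map $H^m_b(H)\to H^{m+2}_b(H\times F)$, $\alpha\mapsto\alpha\times\beta$, is injective.
\end{Lemma}
\begin{proof}
We work with normalized bar complexes and denote cocycles by the same letters as their classes. The boundary map from $\ell^1$-chains of $F$ of degree $2$ to $\ell^1$-chains of degree $1$ is onto, because
$$[g]=\partial\sum_{i\geq0}2^{-i-1}[g^{2^i}|g^{2^i}].$$
By the open mapping theorem, a bounded $2$-cocycle vanishing on all $\ell^1$-cycles is the coboundary of a bounded cochain. So there is an $\ell^1$-cycle $z$ with $\beta(z)=1$.

Suppose that $\alpha\times\beta$ is the coboundary of a bounded cochain $\gamma$. The shuffle map $\nabla$ is a chain map, it is $\ell^1$-bounded in each bidegree, and it is a section of the Alexander--Whitney map. Hence $\alpha$ is, up to sign, the coboundary of the bounded cochain $\sigma\mapsto\gamma(\nabla(\sigma\otimes z))$.
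\end{proof}

Put $D=\Diff^\infty(M,\partial)$ and $n=\dim M$. Take $q\in\partial M$, and coordinates centred at $q$ in which $M$ is given by $x_1\geq0$. The action $\psi\mapsto\psi\circ f^{-1}$ of $f\in D$ on Taylor series at $q$ defines a homomorphism
$$\tau_q:D\longrightarrow\GG.$$
Its values lie in $\GG$ because on $\mm/\mm^2$ they have the form $x_1\mapsto\lambda x_1$ and $x_\nu\mapsto x_\nu+\lambda_\nu x_1$ for $\nu>1$, with $\lambda>0$.

Choose $h_{i\nu}$ as in Theorem \ref{theorem_formal}, with $r=2$ and $b=x_1^2$. By Borel's lemma there are smooth maps $H_i:\RR^n\to\RR^n$ with Taylor series $(h_{i1},\dots,h_{in})$. Let $\chi$ be a smooth compactly supported function equal to $1$ near the origin, and put
$$f_i(x)=x+\chi(x/\varepsilon)\,x_1^2\,H_i(x),\qquad i=1,2.$$
The second summand has $C^1$-norm $O(\varepsilon)$ and vanishes for $x_1=0$. So for small $\varepsilon$ the map $f_i$ defines an element of the identity component of $D$, supported in an arbitrarily small neighbourhood of $q$. We have $\tau_q(f_i^{-1})=a_i$.

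By Theorem \ref{theorem_formal}, the group $F_q=\langle f_1,f_2\rangle$ is free of rank two, and $\tau_q$ maps it isomorphically onto a subgroup with the extension property. Hence every class in $H^m_b(F_q)$ is the restriction of a class in $\tau_q^*H^m_b(\GG)$. By \cite{Brooks} and \cite{Soma}, this proves the theorem for $m=2,3$.

Now let $n\geq2$. Write $m=m_0+2l$ with $m_0\in\{2,3\}$. Choose distinct points $q_0,\dots,q_l\in\partial M$ and groups $F_{q_0},\dots,F_{q_l}$ with disjoint supports. These groups generate their direct product $\Pi\subseteq D$. The restriction of $\tau_{q_i}$ to $\Pi$ factors through the projection onto $F_{q_i}$. So the image of the ring homomorphism $H^*_b(D)\to H^*_b(\Pi)$ contains all the classes
$$\alpha\times\beta_1\times\dots\times\beta_l,\qquad\alpha\in H^{m_0}_b(F_{q_0}),\quad\beta_i\in H^2_b(F_{q_i}).$$
Fix non-zero $\beta_1,\dots,\beta_l$ and let $\alpha$ vary. By Lemma \ref{lemma_cross} these classes form an infinite-dimensional space. This completes the proof of Main Theorem. \qed

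\medskip
The proof applies without change to the identity component of $D$, which contains all the groups $F_q$.

For the analytic statement of the introduction, realize $D^n$ as the ball $\{2x_1-|x|^2\geq0\}$ and take $b=(2x_1-|x|^2)^2$. Choose the algebraically independent coefficients of $h_i=(h_{i1},\dots,h_{in})$ so small that the $h_i$ are entire and the derivatives of $bh_i$ have norm less than $1$ on a slightly larger ball. Then the maps $x\mapsto x+b(x)h_i(x)$ are analytic diffeomorphisms of $D^n$ fixing the boundary. Theorem \ref{theorem_formal}, applied at the origin, gives infinite-dimensional bounded cohomology in degrees $2$ and $3$.

\end{document}
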